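\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathbb V}
\newcommand{\co}{\mathcal O}
\newcommand{\cn}{\mathcal N}
\newcommand{\cz}{\mathcal Z}
\newcommand{\bC}{\mathbf C}
\newcommand{\sfa}{\mathsf A}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Equations for conjugacy classes]{Tanisaki's equations for conjugacy classes of matrices in every characteristic}
\author{Claude}
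\date{Autonomous unpublished manuscript}

\begin{abstract}
The closure of a conjugacy class of matrices is cut out, as a set, by divisibility conditions on the minors of $t-X$. Tanisaki conjectured that these conditions generate the ideal of a nilpotent class, and Weyman proved this in characteristic zero. We prove it over every field and over $\Z$, and we extend it to all conjugacy classes. The proof uses a basis of Pl\"ucker coordinates, indexed by row-strict tableaux, which extends the Springer monomial basis and satisfies unitriangular vanishing conditions. As applications, we show that the Finkelberg--Mirkovi\'c schemes for $GL_N$ are reduced in every characteristic, and we give a moduli description of the Pappas--Rapoport local model for a ramified restriction of scalars of $GL_N$ in every signature.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines the equations of closures of conjugacy classes of matrices in arbitrary characteristic. These varieties are local models for Schubert varieties in the affine Grassmannian \cite{Lu81}. In positive characteristic they also describe the singularities of certain Shimura varieties at ramified primes \cite{PR03}.

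The search for their equations began alongside the study of the cohomology of Springer fibers. De Concini and Procesi \cite{DP81} conjectured generators for the ideal of a nilpotent class, and Tanisaki \cite{Ta82} proposed the generators recalled below. Weyman \cite{We89} proved these conjectures in characteristic zero. Generators for arbitrary classes, again in characteristic zero, were given by Oshima \cite{Os05}.

In positive characteristic the closures are known to be normal \cite{Do90, MK92}, but generators have been found only for special families. Strickland \cite{St87} treated square-zero matrices. Pappas and Rapoport \cite{PR03} conjectured that the entries of $X^e$ and the coefficients of the characteristic polynomial generate a radical ideal, and Muthiah, Weekes and Yacobi \cite{MWY21} proved this in every characteristic. Their theorem covers one nilpotent class for each exponent $e$. To our knowledge the case of a general class has remained open.

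Let $X$ be a generic $n\times n$ matrix and $\lambda$ a partition of $n$. Write $\co_\lambda$ for the class of nilpotent matrices with Jordan blocks of sizes $\lambda_1\geq\lambda_2\geq\cdots$. Tanisaki's equations require that, for each $s$,
\[
t^{\lambda_{s+1}+\lambda_{s+2}+\cdots}\ \text{ divides every $(n-s)\times(n-s)$ minor of } t-X.
\]
Our main result, Theorem~\ref{T:nilpotent}, says that these equations generate the ideal of $\overline{\co}_\lambda$ over every field, and that they define a flat scheme over $\Z$. Theorem~\ref{T:family} extends this to a flat family in which the eigenvalues vary, and so gives the ideal of every conjugacy class.

Our method has a parallel in the work of Precup and Richmond \cite{PRi21} on Springer fibers. They index the monomial basis of \cite{DP81, GP92} by row-strict tableaux, and they control it by evaluating equivariant lifts at fixed points indexed by the same tableaux. The resulting matrix is triangular. We obtain a similar matrix in an exterior algebra. Pl\"ucker coordinates on an affine Schubert variety take the place of monomials, and vectors in the span of that variety take the place of fixed points. Our triangular matrix has ones on the diagonal, so the argument does not depend on the characteristic. This determines all linear forms vanishing on the Schubert variety (Theorem~\ref{T:linear}). A theorem of Littelmann \cite{Li98}, which is the one deep result we quote, then shows that no further equations are needed.

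We give two applications. Corollary~\ref{C:FM} shows that the moduli description of spherical Schubert varieties proposed by Finkelberg and Mirkovi\'c \cite{FM99} is reduced for $GL_N$ over any field. In characteristic zero this is due to Kamnitzer, Muthiah, Weekes and Yacobi \cite{KMWY18}, whose proof relies on Weyman's theorem. Corollary~\ref{C:local} describes the functor of points of the local model of \cite{PR03}, which is defined there as a flat closure. The theorem of \cite{MWY21} gives such a description when the multiplicities in the signature differ by at most one. Ours has no restriction on the signature.

Several ingredients have predecessors. Kreiman, Lakshmibai, Magyar and Weyman \cite{KLMW05, KLMW07} constructed triangular bases of Pl\"ucker coordinates and proposed using them to study nilpotent classes. Linear equations for the affine Grassmannian also underlie \cite{MWY21, MWY22}. Over $\C$, the weight spaces of the quotient in Theorem~\ref{T:linear} are the cohomology rings of Spaltenstein varieties studied by Brundan and Ostrik \cite{BO11}, and its dual is a Demazure module of the kind studied by Chari and Loktev \cite{CL06}. What we need, and prove directly, is a description of the linear relations for every $\lambda$ that holds in all characteristics and can be compared with the minors of $t-X$. We do not use Weyman's theorem, so we also obtain a new proof of it.

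Section~\ref{S:background} fixes notation and states the results we quote. Section~\ref{S:tableaux} introduces the tableau monomials and shows that they span. Section~\ref{S:triangular} proves the triangular vanishing conditions. The two main theorems are proved in Section~\ref{S:equations}, and the applications in Section~\ref{S:geometry}.

\section{Background}\label{S:background}

Unless stated otherwise, $\Bbbk$ is an algebraically closed field of any characteristic. Partitions are padded with zeros. For a partition $\lambda$ of $n$ we set $\lambda_{\leq s}:=\lambda_1+\cdots+\lambda_s$ and $\lambda_{>s}:=n-\lambda_{\leq s}$. Intervals $[p,q)$ consist of integers. For a finite set $C$ of nonnegative integers, $|C|$ is its size and $\|C\|$ is the sum of its elements.

\subsection{Determinantal divisors}

For $A\in M_n(\Bbbk)$ and $0\leq s<n$, let $\Delta_s^A(t)$ be the monic greatest common divisor of the minors of $t-A$ of size $n-s$. If $A\in\co_\lambda$, the Smith normal form gives $\Delta^A_s(t)=t^{\lambda_{>s}}$.

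\begin{defn}\label{D:J}
Let $J_\lambda\subseteq\Z[X]$ be the ideal generated by the coefficients of $t^j$ in the minors of $t-X$ of size $n-s$, for $0\leq s<n$ and $j<\lambda_{>s}$.
\end{defn}

The ideal $J_\lambda$ is homogeneous and vanishes on $\co_\lambda$. It contains $J_{(n)}$, which is generated by the $n$ nonleading coefficients of $\det(t-X)$. The case $\lambda=(n)$ of our theorem is classical.

\begin{lem}\label{L:cone}
The ideal of the variety $\cn$ of nilpotent matrices is $J_{(n)}\Bbbk[X]$.
\end{lem}

\begin{proof}
Since $\cn$ is irreducible of codimension $n$, the ring $\Bbbk[X]/J_{(n)}\Bbbk[X]$ is a complete intersection. The $n$ generators restrict to coordinates on the space of companion matrices, so their differentials are independent at the nilpotent companion matrix. The ring is therefore Cohen--Macaulay and generically reduced, and hence reduced.
\end{proof}

\subsection{Affine Schubert varieties}

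Fix $N\geq0$ and let $\V:=\Bbbk((t))^N/\Bbbk[[t]]^N$. For $1\leq a\leq N$ and $c\geq0$, let $\eps_{a,c}\in\V$ be the class of $t^{-c-1}$ times the $a$-th standard basis vector. Multiplication by $t$ is the operator $\tau$ with $\tau\eps_{a,c}=\eps_{a,c-1}$ for $c>0$ and $\tau\eps_{a,0}=0$.

Let $\Gr_\lambda$ be the set of $n$-dimensional $\tau$-stable subspaces of $\V$ on which $\tau$ has Jordan type $\lambda$. Its closure $Y_\lambda\subseteq\mathbb P(\bigwedge^n\V)$ in the Pl\"ucker embedding is a Schubert variety of the affine Grassmannian. Let $D_\lambda\subseteq\bigwedge^n\V$ be the span of the Pl\"ucker vectors of $\Gr_\lambda$. For $\eta\in\ker\tau^m$ put
\[
\omega_m(\eta):=\eta\wedge\tau\eta\wedge\cdots\wedge\tau^{m-1}\eta,
\]
with $\omega_0(0)=1$. Choosing Jordan bases shows that $D_\lambda$ is spanned by the products
\begin{equation}\label{E:products}
\omega_{\lambda_1}(\eta_1)\wedge\omega_{\lambda_2}(\eta_2)\wedge\cdots,\qquad \eta_i\in\ker\tau^{\lambda_i}.
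\end{equation}

Let $E=\bigoplus_nE^n$ be the exterior algebra on symbols $e_{a,c}$ dual to the $\eps_{a,c}$. It pairs with $\bigwedge\V$ by determinants. Given a commutative $\Bbbk$-algebra $R$, a matrix $A\in M_n(R)$ and vectors $u_1,\ldots,u_N\in R^n$, define a linear map $\Phi_{A,u}:E^n\to R$ by
\[
\Phi_{A,u}(e_{a_1,c_1}\wedge\cdots\wedge e_{a_n,c_n}):=\det(A^{c_1}u_{a_1},\ldots,A^{c_n}u_{a_n}).
\]
Suppose $\eta_1,\ldots,\eta_n$ is a basis of a $\tau$-stable subspace. Write $\tau\eta_i=\sum_jA_{ij}\eta_j$ and $(u_a)_i=\langle e_{a,0},\eta_i\rangle$. Then $\langle e_{a,c},\eta_i\rangle=(A^cu_a)_i$, and so
\begin{equation}\label{E:pairing}
\langle\xi,\eta_1\wedge\cdots\wedge\eta_n\rangle=\Phi_{A,u}(\xi)\qquad\text{for all }\xi\in E^n.
\end{equation}

When $N=n$ and $u$ is the standard basis, we write $\Phi_A$ for $\Phi_{A,u}$. We also set $p_0:=e_{1,0}\wedge\cdots\wedge e_{n,0}$. The next lemma is due to Lusztig \cite{Lu81}.

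\begin{lem}\label{L:chart}
Let $N=n$. There is an isomorphism from $\cn$ onto $Y_{(n)}\cap\{p_0\neq0\}$ which carries each $\overline{\co}_\lambda$ onto $Y_\lambda\cap\{p_0\neq0\}$. Under it, $\xi/p_0$ pulls back to the function $A\mapsto\Phi_A(\xi)$.
\end{lem}

\begin{proof}
Send $A\in\cn$ to the span of the vectors $\eta_i=\sum_{a,c}(A^c)_{ia}\eps_{a,c}$. Conversely, a $\tau$-stable subspace with $p_0\neq0$ has a unique basis with $\langle e_{a,0},\eta_i\rangle=\delta_{ia}$, and we send it to the matrix of $\tau$ in this basis. These are mutually inverse morphisms that preserve Jordan types. Now take closures and apply \eqref{E:pairing}.
\end{proof}

\subsection{Demazure modules}\label{S:demazure}

Let $N=n\geq2$, and let $V_\Z$ be the Kostant $\Z$-form of the basic representation of $\widehat{\mathfrak{sl}}_n$. For an element $w$ of the affine Weyl group, let $V_w\subseteq V_\Z\otimes\Bbbk$ be the Demazure module. The Schubert variety $\Sigma_w\subseteq\mathbb P(V_w)$ is the closure of the Borel orbit of the extremal line indexed by $w$. We use the following consequence of standard monomial theory. Its finite-dimensional analogue is due to Ramanathan \cite{Ra87}.

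\begin{thm}[Littelmann \cite{Li98}]\label{T:Littelmann}
In every characteristic:
\begin{enumerate}
\item $V_w$ is spanned by $\Sigma_w$, and $\dim V_w$ does not depend on $\Bbbk$;
\item if $w'\leq w$, then the ideal of $\Sigma_{w'}$ in the homogeneous coordinate ring of $\Sigma_w$ is generated by linear forms.
\end{enumerate}
\end{thm}

Part (2) comes from the following form of the theorem. The coordinate ring of $\Sigma_w$ has a basis of standard monomials in certain linear forms. Each of these monomials either has a first factor vanishing on $\Sigma_{w'}$ or is standard on $\Sigma_{w'}$, and those of the second kind restrict to a basis of the coordinate ring of $\Sigma_{w'}$.

We recall the usual dictionary between $\Sigma_w$ and lattices; see \cite{KLMW05}. The lattice $V_\Z$ lies in the integral semi-infinite wedge space. This gives a linear map $\iota$ from $V_\Z\otimes\Bbbk$ to the semi-infinite wedge space over $\Bbbk$. It commutes with the root subgroups, and it is injective when $\Bbbk=\C$. We regard $\bigwedge^n\V$ as a subspace of the wedge space by wedging with the lattice $\Bbbk[[t]]^n$. For each partition $\lambda$ of $n$ there is an element $w_\lambda\leq w_{(n)}$, independent of $\Bbbk$, such that $\iota$ carries the Schubert cell of $w_\lambda$ onto the dense Iwahori orbit in $\Gr_\lambda$. In particular,
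\begin{equation}\label{E:iota}
\iota(V_{w_\lambda})=D_\lambda.
\end{equation}
We do not assume that $\iota$ is injective in positive characteristic. The injectivity we need is proved in Lemma~\ref{L:linearly}.

\section{Row-strict tableaux and exterior monomials}\label{S:tableaux}

In this section $N$ is arbitrary and $\lambda$ is allowed to be empty. Our inductions remove the index $a=1$. A prime, as in $E'$, $\V'$ or $D'_\lambda$, denotes the object built from the indices $2,\ldots,N$ alone.

\subsection{Standard monomials}

For $C=\{c_1<\cdots<c_b\}$ put $e_{a,C}:=e_{a,c_1}\wedge\cdots\wedge e_{a,c_b}$. The monomials
\[
e_{\bC}:=e_{1,C_1}\wedge\cdots\wedge e_{N,C_N},\qquad \bC=(C_1,\ldots,C_N),
\]
form a basis of $E$. We define $\eps_{a,C}$ and the dual basis $\eps_\bC$ in the same way.

For $C\subseteq[0,\lambda_1)$, let $\lambda[C]$ be the partition of $n-|C|$ with parts
\[
\lambda[C]_i:=\lambda_i-|C\cap[\lambda_{i+1},\lambda_i)|.
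\]
It is obtained by shortening column $c+1$ of $\lambda$ by one box for each $c\in C$ and then sorting the columns. Summing over the first $s$ parts gives
\begin{equation}\label{E:sums}
\lambda[C]_{\leq s}=\lambda_{\leq s}-|\{c\in C\mid c\geq\lambda_{s+1}\}|.
\end{equation}

\begin{defn}
The sequence $\bC$, or the monomial $e_\bC$, is \textbf{$\lambda$-standard} if $C_1\subseteq[0,\lambda_1)$ and $(C_2,\ldots,C_N)$ is $\lambda[C_1]$-standard. The empty sequence is standard only for the empty partition.
\end{defn}

Let $\mu$ be the partition conjugate to $\lambda$. A \textbf{row-strict tableau} of shape $\mu$ is a filling with entries in $\{1,\ldots,N\}$ that strictly decreases along each row. An entry may occur in several rows. Given such a tableau and a value $a$, erase the entries less than $a$. Number the nonempty rows $0,1,2,\ldots$ in order of decreasing length, breaking ties from top to bottom, and let $C_a$ be the set of numbers of the rows ending in $a$. Since the rows of $\mu$ are the columns of $\lambda$, this is a bijection from row-strict tableaux to $\lambda$-standard sequences. There are therefore $\prod_j\binom{N}{\mu_j}$ standard monomials.

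\begin{example}\label{Ex:two}
Let $N=2$ and $\lambda=(2)$, so that $\mu$ is a column of two boxes. The table lists each tableau by its entries from top to bottom, together with its standard monomial and the image of that monomial under $\Phi_X$.
\[
\begin{array}{c|cccc}
\text{tableau}&2,2&1,2&2,1&1,1\\ \hline
e_\bC&e_{2,0}\wedge e_{2,1}&e_{1,0}\wedge e_{2,0}&e_{1,1}\wedge e_{2,0}&e_{1,0}\wedge e_{1,1}\\
\Phi_X(e_\bC)&-x_{12}&1&x_{11}&x_{21}
\end{array}
\]
\end{example}

\subsection{Straightening}

For $S=\{a_1<\cdots<a_s\}\subseteq\{1,\ldots,N\}$ and $j\in\Z$, define
\[
\Omega_{S,j}:=\sum_{c_1+\cdots+c_s=j-s}e_{a_1,c_1}\wedge\cdots\wedge e_{a_s,c_s}.
\]
In particular, $\Omega_{\emptyset,0}=1$ and $\Omega_{\emptyset,j}=0$ for $j\neq0$.

\begin{defn}
Let $K_\lambda$ be the ideal of $E$ generated by the elements $\Omega_{S,j}$ with $j>\lambda_{\leq|S|}$. We write $K^n_\lambda:=K_\lambda\cap E^n$.
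\end{defn}

\begin{rem}
Suppose $N=n$, and identify $e_{1,c_1}\wedge\cdots\wedge e_{n,c_n}$ with $x_1^{c_1}\cdots x_n^{c_n}$. Then $\Omega_{S,j}$ corresponds to a complete symmetric polynomial in the variables indexed by $S$. The standard monomials of this form are the Springer monomials of shape $\mu$, with the tableau indexing of \cite{PRi21}.
\end{rem}

We will use one property of Schur polynomials twice. Given vectors $v_0,v_1,\ldots$ in a vector space and $p\geq0$, let $\sfa$ be the linear map on $\Bbbk[y_1,\ldots,y_p]$ with
\[
\sfa(y_1^{c_1}\cdots y_p^{c_p}):=v_{c_1}\wedge\cdots\wedge v_{c_p}.
\]
For a set $P=\{q_1<\cdots<q_p\}$ of nonnegative integers, let $s_P:=\det(y_i^{q_j})/\det(y_i^{j-1})$. This is a symmetric polynomial with integer coefficients, homogeneous of degree $\|P\|-\binom p2$.

\begin{lem}\label{L:Schur}
If $c=(c_1,\ldots,c_p)$ has a repeated entry, then $\sfa(s_Py^c)=0$. If $c$ is a rearrangement of $(0,\ldots,p-1)$, then $\sfa(s_Py^c)=\pm v_{q_1}\wedge\cdots\wedge v_{q_p}$.
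\end{lem}

\begin{proof}
For any $g$, the element $\sfa(g)$ is the sum over $r_1<\cdots<r_p$ of $v_{r_1}\wedge\cdots\wedge v_{r_p}$ times the coefficient of $y^r$ in $\sum_{w\in S_p}\sgn(w)\,w(g)$. For $g=s_Py^c$, this antisymmetrization is $s_P\det(y_i^{c_j})$. It equals $0$ in the first case and $\pm\det(y_i^{q_j})$ in the second.
\end{proof}

The next lemma shows that the relations for $\lambda[C]$ follow from those for $\lambda$, up to later terms.

\begin{lem}\label{L:straighten}
Let $C\subseteq[0,\lambda_1)$. Then
\[
e_{1,C}\wedge K'_{\lambda[C]}\ \subseteq\ K_\lambda+\sum_{|C'|=|C|,\ \|C'\|>\|C\|}e_{1,C'}\wedge E'.
\]
\end{lem}

\begin{proof}
The right side is closed under right multiplication by $E'$. It therefore suffices to treat $e_{1,C}\wedge\Omega_{S,j}$, where $S\subseteq\{2,\ldots,N\}$ has size $s$ and $j>\lambda[C]_{\leq s}$. Put
\[
m:=\lambda_{s+1},\qquad C^+:=\{c\in C\mid c\geq m\},\qquad p:=|C^+|,\qquad G_r:=\Omega_{S,\lambda_{\leq s}-r}.
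\]
By \eqref{E:sums} we have $\Omega_{S,j}=G_i$ for some $i<p$. Since $G_r\in K_\lambda$ for $r<0$, we may assume $0\leq i<p$.

For every $c\geq0$, the ideal $K_\lambda$ contains
\[
\Omega_{\{1\}\cup S,\ \lambda_{\leq s+1}+1+c}=\sum_{c'\geq0}e_{1,c'}\wedge G_{c'-m-c}.
\]
Discarding the terms in which $G$ has a negative index gives $\sum_{r\geq0}e_{1,m+c+r}\wedge G_r\in K_\lambda$. Define $\sfa$ using $p$ variables and the vectors $v_c=e_{1,m+c}$. Multiplying the last relation by $p-1$ further vectors $v_c$, we find that
\begin{equation}\label{E:relation}
\sum_{r\geq0}\sfa(y_1^rg)\wedge G_r\in K_\lambda\qquad\text{for all }g\in\Bbbk[y_1,\ldots,y_p].
\end{equation}

Take $g=s_P\,y_2^{c_2}\cdots y_p^{c_p}$, where $P=\{c-m\mid c\in C^+\}$ and $\{c_2,\ldots,c_p\}=[0,p)\setminus\{i\}$. By Lemma~\ref{L:Schur}, the terms of \eqref{E:relation} with $r<p$ and $r\neq i$ vanish, and the term with $r=i$ is $\pm e_{1,C^+}\wedge G_i$. For $r\geq p$, the element $\sfa(y_1^rg)$ is a combination of monomials $e_{1,C''}$ with $|C''|=p$ and
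\[
\|C''\|=\|C^+\|+r-i>\|C^+\|.
\]
Multiplying \eqref{E:relation} on the left by $e_{1,C\setminus C^+}$ finishes the proof.
\end{proof}

\begin{prop}\label{P:span}
The $\lambda$-standard monomials span $E^n/K^n_\lambda$.
\end{prop}

\begin{proof}
We induct on $N$, the case $N=0$ being immediate. Consider $e_{1,C}\wedge\xi'$, where $\xi'\in E'$ has degree $n-|C|$. If $C\not\subseteq[0,\lambda_1)$, this element lies in $K_\lambda$, because $e_{1,c}=\Omega_{\{1\},c+1}\in K_\lambda$ for $c\geq\lambda_1$. Otherwise, by induction, $\xi'$ is a combination of $\lambda[C]$-standard monomials plus an element of $K'_{\lambda[C]}$. By Lemma~\ref{L:straighten}, the element $e_{1,C}\wedge\xi'$ is then congruent modulo $K_\lambda$ to a combination of $\lambda$-standard monomials and terms $e_{1,C'}\wedge\xi''$ with $\|C'\|>\|C\|$. There are finitely many subsets of $[0,\lambda_1)$, so descending induction on $\|C\|$ completes the proof.
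\end{proof}

\section{Determinant formulas and triangular vanishing}\label{S:triangular}

We now show that $K^n_\lambda$ is exactly the space of linear forms vanishing on $Y_\lambda$. The first step compares $K_\lambda$ with Tanisaki's equations.

\subsection{A determinant formula}

\begin{prop}\label{P:det}
Let $R$ be a commutative $\Bbbk$-algebra, and suppose $J_\lambda$ vanishes at $A\in M_n(R)$. Then $\Phi_{A,u}(K^n_\lambda)=0$ for all $u_1,\ldots,u_N\in R^n$.
\end{prop}

\begin{proof}
Let $S=\{a_1<\cdots<a_s\}$ with $s\leq n$, and let $\xi$ be a monomial of degree $n-s$. The factors of $\xi$ determine vectors $w_{s+1},\ldots,w_n\in R^n$ of the form $A^cu_a$. In $R((t^{-1}))$ we have $(t-A)^{-1}=\sum_{c\geq0}A^ct^{-c-1}$, and hence
\[
\sum_j\Phi_{A,u}(\Omega_{S,j}\wedge\xi)\,t^{-j}
=\det\big((t-A)^{-1}u_{a_1},\ldots,(t-A)^{-1}u_{a_s},w_{s+1},\ldots,w_n\big).
\]
Since $\det(t-A)=t^n$, the right side equals
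\[
t^{-n}\det\big(u_{a_1},\ldots,u_{a_s},(t-A)w_{s+1},\ldots,(t-A)w_n\big).
\]
By Laplace expansion and the Cauchy--Binet formula, this last determinant is an $R$-linear combination of minors of $t-A$ of size $n-s$. It therefore lies in $t^{\lambda_{>s}}R[t]$. It follows that the coefficient of $t^{-j}$ vanishes for $j>n-\lambda_{>s}=\lambda_{\leq s}$.
\end{proof}

\subsection{Triangular vanishing}

Write $\bC'\prec\bC$ if, at the first index $a$ where the two sequences differ, we have $|C'_a|=|C_a|$ and $\|C'_a\|<\|C_a\|$. This is a partial order. We will attach to each standard sequence a vector of $D_\lambda$ that plays the role of a fixed point in \cite{PRi21}. These vectors are built one index at a time.

\begin{lem}\label{L:lift}
Let $C\subseteq[0,\lambda_1)$ and $\psi'\in D'_{\lambda[C]}$. Then there exists $\psi\in D_\lambda$ such that
\[
\psi-\eps_{1,C}\wedge\psi'\ \in\ \sum_{|C'|=|C|,\ \|C'\|<\|C\|}\eps_{1,C'}\wedge{\textstyle\bigwedge}\V'.
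\]
\end{lem}

\begin{proof}
First suppose that $\lambda=(m)$ has one part, and put $b=|C|$. By linearity we may assume that $\psi'=\omega_{m-b}(\eta')$. Choose $\tilde\eta\in\V'$ with $\tau^b\tilde\eta=\eta'$, so that $\tau^m\tilde\eta=0$. Define $\sfa$ using $b$ variables and the vectors $v_j=\tau^j\eps_{1,m-1}$. For every polynomial $g(y)=\sum_rg_ry^r$ over $\Bbbk$, the space $D_{(m)}$ contains
\[
\omega_m\big(g(\tau)v_0+\tilde\eta\big)=\bigwedge_{j=0}^{m-1}\big(g(\tau)v_j+\tau^j\tilde\eta\big).
\]
This expression is a polynomial in the $g_r$. Since $\Bbbk$ is infinite, each of its coefficients lies in $D_{(m)}$.

For a homogeneous or inhomogeneous symmetric polynomial $f(y_1,\ldots,y_b)$, set
\[
\psi_f:=\sum_{I=\{j_1<\cdots<j_b\}\subseteq[0,m)}\pm\,\sfa(f\,y_1^{j_1}\cdots y_b^{j_b})\wedge\bigwedge_{j\in[0,m)\setminus I}\tau^j\tilde\eta,
\]
where the sign is that of the shuffle determined by $I$. The part of the expression above of degree $b$ in the $g_r$ is $\psi_f$ for $f=g(y_1)\cdots g(y_b)$. The coefficients of this product, viewed as a polynomial in the $g_r$, are the monomial symmetric polynomials. Hence $\psi_f\in D_{(m)}$ for every symmetric $f$.

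Take $f=s_P$ with $P=\{m-1-c\mid c\in C\}$. By Lemma~\ref{L:Schur}, the term $I=[0,b)$ is $\pm\eps_{1,C}\wedge\omega_{m-b}(\eta')$. Any other $I$ contributes only monomials $\eps_{1,C'}$ with $|C'|=b$ and
\[
\|C'\|=\|C\|-\|I\|+\tbinom b2<\|C\|.
\]
So one of $\pm\psi_f$ has the required form.

Now let $\lambda$ be arbitrary, and put $C^{(i)}:=C\cap[\lambda_{i+1},\lambda_i)$. By \eqref{E:products} we may assume that $\psi'=\psi'_1\wedge\psi'_2\wedge\cdots$, where $\psi'_i\in D'_{(\lambda_i-|C^{(i)}|)}$. Apply the one-part case to $(\lambda_i)$, $C^{(i)}$ and $\psi_i'$ to obtain $\psi_i\in D_{(\lambda_i)}$. The product $\psi_1\wedge\psi_2\wedge\cdots$ lies in $D_\lambda$. The sets $C^{(i)}$ are disjoint and have union $C$, so the product of the leading terms is $\pm\eps_{1,C}\wedge\psi'$. Every other term involves a set $C'$ of the same size and smaller sum.
\end{proof}

\begin{prop}\label{P:triangular}
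For each $\lambda$-standard sequence $\bC$ there is a vector $\psi_\bC\in D_\lambda$ such that:
\begin{enumerate}
\item $\langle e_\bC,\psi_\bC\rangle=1$, and
\item $\langle e_{\bC'},\psi_\bC\rangle=0$ unless $\bC'\preceq\bC$.
\end{enumerate}
\end{prop}

\begin{proof}
For $N=0$ take $\psi_\emptyset=1$. For $N>0$, induction provides a vector in $D'_{\lambda[C_1]}$ for the sequence $(C_2,\ldots,C_N)$. Apply Lemma~\ref{L:lift} to this vector with $C=C_1$.
\end{proof}

\begin{thm}\label{T:linear}
The $\lambda$-standard monomials form a basis of $E^n/K^n_\lambda$, and the vectors $\psi_\bC$ form a basis of $D_\lambda$. Moreover, $K^n_\lambda$ is the annihilator of $D_\lambda$ in $E^n$. In particular, $\dim D_\lambda$ does not depend on $\Bbbk$.
\end{thm}

\begin{proof}
By \eqref{E:pairing} and Proposition~\ref{P:det}, the space $K^n_\lambda$ annihilates $D_\lambda$. So $D_\lambda$ embeds in the dual of $E^n/K^n_\lambda$. By Proposition~\ref{P:span}, the standard monomials span this quotient. By Proposition~\ref{P:triangular}, their pairings with the $\psi_\bC$ form a unitriangular matrix. Both families are therefore bases, and the pairing between the two spaces is perfect.
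\end{proof}

\begin{example}
In Example~\ref{Ex:two}, the only nonstandard monomials of degree two that avoid the generators $e_{a,c}$ with $c\geq2$ are $e_{1,0}\wedge e_{2,1}$ and $e_{1,1}\wedge e_{2,1}$. The first is straightened by
\[
\Omega_{\{1,2\},3}=e_{1,0}\wedge e_{2,1}+e_{1,1}\wedge e_{2,0},
\]
whose image under $\Phi_X$ is the trace of $X$. The second is congruent to $\Omega_{\{1,2\},4}$, and its image is $\det X$. For $\bC=(\{1\},\{0\})$ the construction above gives $\psi_\bC=\eps_{1,1}\wedge\eps_{2,0}-\eps_{1,0}\wedge\eps_{2,1}$.
\end{example}

\section{Nilpotent classes and arbitrary classes}\label{S:equations}

\subsection{Nilpotent classes}

Our main theorem is the following.

\begin{thm}\label{T:nilpotent}
Let $\lambda$ be a partition of $n$.
\begin{enumerate}
\item For every field $\Bbbk$, the ideal $J_\lambda\Bbbk[X]$ is prime. If $\Bbbk$ is algebraically closed, it is the ideal of $\overline{\co}_\lambda$.
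\item The ring $\Z[X]/J_\lambda$ is a free $\Z$-module.
\end{enumerate}
\end{thm}

For the proof we first transfer Littelmann's theorem to the Pl\"ucker embedding.

\begin{lem}\label{L:linearly}
Let $N=n\geq2$. The ideal of $Y_\lambda$ in the homogeneous coordinate ring of $Y_{(n)}$ is generated by the image of $K^n_\lambda$.
\end{lem}

\begin{proof}
By \eqref{E:iota}, the map $\iota:V_{w_{(n)}}\to D_{(n)}$ is surjective. It is bijective when $\Bbbk=\C$. By Theorems~\ref{T:Littelmann}(1) and~\ref{T:linear}, neither dimension depends on $\Bbbk$, so it is bijective for every $\Bbbk$. It therefore identifies $\Sigma_{w_\lambda}\subseteq\Sigma_{w_{(n)}}$ with $Y_\lambda\subseteq Y_{(n)}$ as embedded projective varieties. By Theorem~\ref{T:Littelmann}(2), the ideal of $Y_\lambda$ is generated by the linear forms vanishing on $D_\lambda$. By Theorem~\ref{T:linear}, these are the restrictions of the elements of $K^n_\lambda$.
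\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:nilpotent}]
The case $n=1$ is trivial, so let $N=n\geq2$. For (1) we may assume that $\Bbbk$ is algebraically closed, since primality descends along field extensions. Restrict Lemma~\ref{L:linearly} to the chart $p_0\neq0$. By Lemma~\ref{L:chart}, the ideal of $\overline{\co}_\lambda$ in $\Bbbk[\cn]$ is generated by $\Phi_X(K^n_\lambda)$. By Lemma~\ref{L:cone}, its ideal in $\Bbbk[X]$ is therefore generated by $J_{(n)}$ and $\Phi_X(K^n_\lambda)$. Proposition~\ref{P:det}, applied to $R=\Bbbk[X]/J_\lambda\Bbbk[X]$, shows that $\Phi_X(K_\lambda^n)\subseteq J_\lambda\Bbbk[X]$. Also $J_{(n)}\subseteq J_\lambda$. Thus the ideal of $\overline{\co}_\lambda$ is contained in $J_\lambda\Bbbk[X]$. The reverse inclusion holds because $J_\lambda$ vanishes on $\co_\lambda$. This proves (1).

For (2), let $B=\Z[X]/J_\lambda$ and let $\bar B$ be its quotient by the torsion ideal. Each graded piece of $\bar B$ is free of finite rank, so $\bar B\otimes\mathbb F_p$ has the same Hilbert function as $B\otimes\mathbb Q$. Its Krull dimension is thus $\dim\co_\lambda=n^2-\sum_j\mu_j^2$, where $\mu$ is conjugate to $\lambda$. By (1), $B\otimes\mathbb F_p$ is a domain of the same dimension, so the surjection $B\otimes\mathbb F_p\to\bar B\otimes\mathbb F_p$ is an isomorphism. Hence no graded piece of $B$ has $p$-torsion. As $p$ is arbitrary, $B$ is free.
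\end{proof}

\begin{example}
Let $\lambda=(4,2,2)$. Then $J_\lambda$ is generated by $J_{(8)}$, the coefficients of $1,t,t^2,t^3$ in the minors of $t-X$ of size $7$, and the coefficients of $1,t$ in the minors of size $6$.

Rank conditions do not suffice here. As a set, $\overline{\co}_\lambda$ is cut out by $J_{(8)}$, the entries of $X^4$, and the minors of $X$, $X^2$, $X^3$ of sizes $6$, $3$, $2$ respectively. Those of these equations having degree at most $5$ all vanish on $\co_{(4,4)}$. However, the coefficient of $t$ in a minor of $t-X$ of size $6$ has degree $5$, and one such minor equals $\pm t$ at the Jordan matrix of type $(4,4)$.
\end{example}

\subsection{Arbitrary classes}

Let $\alpha=(\alpha_1,\ldots,\alpha_k)$ be a sequence of nonnegative integers with sum $n$. Let $\lambda$ be the conjugate of the partition obtained by sorting $\alpha$. Introduce variables $z=(z_1,\ldots,z_k)$ and set
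\[
\Delta_s(t):=\prod_{j=1}^k(t-z_j)^{\max(\alpha_j-s,\,0)}.
\]
This polynomial has degree $\lambda_{>s}$ in $t$.

\begin{defn}
Let $\mathcal J_\alpha\subseteq\Z[z][X]$ be generated by the coefficients of the remainders obtained on dividing the minors of $t-X$ of size $n-s$ by $\Delta_s(t)$, for $0\leq s<n$.
\end{defn}

These generators are homogeneous when the $z_j$ and the entries of $X$ have degree one. At $z=0$ they become the generators of $J_\lambda$. The $z_j$ are the equivariant parameters of \cite{KP12, PRi21}: the diagonal matrices satisfying $\mathcal J_\alpha$ are those whose entries list each $z_j$ exactly $\alpha_j$ times.

For $\mathbf a\in\Bbbk^k$, let $\co_{\alpha,\mathbf a}$ be the following conjugacy class. Its Jordan type at an eigenvalue $c$ is the conjugate of the partition formed by the $\alpha_j$ with $a_j=c$. Every conjugacy class arises in this way. By the Smith normal form, each $A\in\co_{\alpha,\mathbf a}$ has $\Delta^A_s=\Delta_s|_{z=\mathbf a}$. The usual formula for the dimension of a centralizer gives
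\[
\dim\co_{\alpha,\mathbf a}=n^2-\sum_j\alpha_j^2=\dim\co_\lambda.
\]

\begin{thm}\label{T:family}
The ring $\Z[z][X]/\mathcal J_\alpha$ is a free $\Z[z]$-module. For every algebraically closed field $\Bbbk$ and every $\mathbf a\in\Bbbk^k$, setting $z=\mathbf a$ in $\mathcal J_\alpha$ gives the prime ideal of $\overline{\co}_{\alpha,\mathbf a}$.
\end{thm}

\begin{proof}
Let $I\subseteq\Bbbk[X]$ be the specialization of $\mathcal J_\alpha$, and let $\mathfrak p$ be the ideal of $\overline{\co}_{\alpha,\mathbf a}$, so that $I\subseteq\mathfrak p$. Write $\gr$ for the ideal of top-degree forms. Each nonzero generator of $J_\lambda\Bbbk[X]$ is the top-degree form of the corresponding generator of $I$, so
\[
J_\lambda\Bbbk[X]\subseteq\gr I\subseteq\gr\mathfrak p.
\]
The first ideal is prime by Theorem~\ref{T:nilpotent}. The quotients by the first and the last both have dimension $\dim\co_\lambda$. Hence all three ideals are equal, and so $I=\mathfrak p$.

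By Theorem~\ref{T:nilpotent}(2), there are homogeneous $f_i\in\Z[X]$ whose classes form a $\Z$-basis of $\Z[X]/J_\lambda$. They span $\Z[z][X]/\mathcal J_\alpha$ over $\Z[z]$ by the graded Nakayama lemma. For every $\mathbf a\in\C^k$ we have $\gr I=J_\lambda\C[X]$, so the $f_i$ form a basis of $\C[X]/I$. The coefficients of a relation among the $f_i$ therefore vanish on $\C^k$, and so are zero.
\end{proof}

\begin{cor}
Let $A$ be an $n\times n$ matrix over an algebraically closed field. The ideal of the closure of its conjugacy class is generated by the coefficients of the remainders of the minors of $t-X$ of size $n-s$ modulo $\Delta^A_s(t)$, for $0\leq s<n$.
\end{cor}

\section{Connections with affine Grassmannians and local models}\label{S:geometry}

Theorem~\ref{T:family} can be stated without coordinates. Let $R$ be a commutative ring, and let $M$ be an $R[t]$-module that is locally free of rank $n$ over $R$. If $t$ acts by the matrix $A$ in a local basis, then $t-A$ is a presentation matrix for $M$. The Fitting ideal $\Fitt_s(M)\subseteq R[t]$ is therefore generated locally by the minors of $t-A$ of size $n-s$.

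Fix $N\geq\max_j\alpha_j$. For a $\Z[z]$-algebra $R$, let $\cz_\alpha(R)$ be the set of quotients $R[t]^N\twoheadrightarrow M$ that are locally free of rank $n$ over $R$ and satisfy
\begin{equation}\label{E:Fitting}
\Fitt_s(M)\subseteq\Delta_s(t)\,R[t]\qquad\text{for all }s\geq0.
\end{equation}
This defines a closed subscheme $\cz_\alpha$ of the Quot scheme of the affine line over $\Z[z]$.

\begin{prop}\label{P:quot}
The scheme $\cz_\alpha$ is flat over $\Z[z]$, and its fibers are geometrically integral.
\end{prop}

\begin{proof}
The bundle of $R$-bases of $M$ is a $GL_n$-torsor over $\cz_\alpha$. It is the open subscheme of
\[
\operatorname{Spec}\big(\Z[z][X]/\mathcal J_\alpha\big)\times\mathbb A^{nN}
\]
on which the $N$ vectors generate $R^n$ as an $R[t]$-module. This open set meets every fiber, because a matrix in $\co_{\alpha,\mathbf a}$ has at most $\max_j\alpha_j\leq N$ Jordan blocks for each eigenvalue. By Theorem~\ref{T:family}, the torsor is flat over $\Z[z]$ with geometrically integral fibers. Both properties descend to $\cz_\alpha$.
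\end{proof}

The fiber at $z=0$ is the scheme proposed in \cite{FM99} as a moduli description of a spherical Schubert variety.

\begin{cor}\label{C:FM}
Let $\lambda$ be a partition of $n$ with at most $N$ parts. Over any field, consider the scheme of lattices $L\subseteq R[[t]]^N$ whose quotient is locally free of rank $n$ over $R$ and which satisfy
\[
{\textstyle\bigwedge^{N-s}}L\ \subseteq\ t^{\lambda_{>s}}{\textstyle\bigwedge^{N-s}}R[[t]]^N\qquad\text{for }0\leq s<N.
\]
This scheme is reduced. It is thus the Schubert variety of $\lambda$ in the affine Grassmannian of $GL_N$.
\end{cor}

\begin{proof}
Take $\alpha$ conjugate to $\lambda$ and set $z=0$. A module satisfying \eqref{E:Fitting} is then killed by $t^n$, so it has the form $R[[t]]^N/L$ for a lattice $L$. Fitting ideals commute with the base change $R[t]\to R[[t]]$, and they can be computed from the presentation $L\to R[[t]]^N$. The displayed conditions are therefore equivalent to \eqref{E:Fitting}. Now apply Proposition~\ref{P:quot}.
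\end{proof}

Finally, let $F/F_0$ be a totally ramified separable extension of local fields of degree $k$, with Galois closure $\widetilde F$. Let $\pi$ be a uniformizer of $F$, with conjugates $a_1,\ldots,a_k\in\co_{\widetilde F}$. Fix a signature $\alpha$ with $0\leq\alpha_j\leq N$. The naive local model assigns to an $\co_{\widetilde F}$-algebra $R$ the quotient modules $M$ of $(\co_F\otimes_{\co_{F_0}}R)^N$ that are locally free of rank $n$ over $R$ and on which $\pi$ has characteristic polynomial $\prod_j(t-a_j)^{\alpha_j}$. Its generic fiber is a product of Grassmannians, but it is usually not flat. Pappas and Rapoport \cite{PR03} define the local model $M^{\mathrm{loc}}$ as the scheme-theoretic closure of the generic fiber. (They work with submodules, which is equivalent by duality.)

\begin{cor}\label{C:local}
For every signature $\alpha$, the scheme $M^{\mathrm{loc}}$ over $\co_{\widetilde F}$ is the subfunctor of the naive local model on which
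\[
\Fitt_s(M)\subseteq\prod_{j=1}^k(t-a_j)^{\max(\alpha_j-s,\,0)}\,R[t]\qquad\text{for all }s\geq0,
\]
where $t$ acts on $M$ as $\pi$.
\end{cor}

\begin{proof}
Let $\cz$ be the base change of $\cz_\alpha$ along $z_j\mapsto a_j$. By Proposition~\ref{P:quot}, it is flat over $\co_{\widetilde F}$ and has reduced generic fiber. The $a_j$ are distinct, so $\co_{\alpha,\mathbf a}$ is a semisimple class and is closed. The geometric points of the generic fiber of $\cz$ are thus the quotients on which $t$ is diagonalizable with multiplicities $\alpha_j$. It follows that $\cz$ and the naive model have the same generic fiber. Both are closed in the Quot scheme and $\cz$ is flat, so $\cz=M^{\mathrm{loc}}$. In particular $\cz$ lies in the naive model, where it is cut out by the stated conditions.
\end{proof}

The polynomials in Corollary~\ref{C:local} are fixed by every Galois automorphism that preserves the signature. The same description therefore holds over the ring of integers of the reflex field.

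\end{document}
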